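\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bN}{\mathbf N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
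\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\hX}{\widehat X}

\title[Characters and invariant random subgroups of $\Aut(F_n)$]{Rigidity of characters and invariant random subgroups of the automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogues for $\Aut(F_n)$ of the Stuck--Zimmer theorem and of Bekka's character rigidity theorem, in every sufficiently large finite rank $n$. An ergodic invariant random subgroup of $\SAut(F_n)$ that contains a Nielsen transformation with probability at least $2^{-cn}$ is a random conjugate of a congruence subgroup. A Thoma character whose value at a Nielsen transformation has modulus at least $2^{-cn}$ is finite-dimensional, and comes from the action on the generating tuples of a finite group. In both cases the number in question is exponentially close to the reciprocal of an integer. Nothing is assumed about the index or the dimension.
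\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group on $x_1,\dots,x_n$, and let $G=\SAut(F_n)$ be the preimage of $\SL_n(\ZZ)$ in $\Aut(F_n)$. The role of an elementary matrix in $G$ is played by the \emph{Nielsen transformation}
\[
\lambda:\ x_2\mapsto x_2x_1,\qquad x_i\mapsto x_i\quad (i\ne2).
\]
The group $G$ acts on $\Hom(F_n,B)=B^n$ for every group $B$. A \emph{congruence subgroup} of $G$ is one that contains the kernel of this action for some finite $B$.

An \emph{invariant random subgroup} of a countable group is a random subgroup whose law is invariant under conjugation \cite{AGV}. For special linear groups these are very rigid. If $n\ge3$, an ergodic invariant random subgroup of $\SL_n(\ZZ)$ is central or has finite index, by Stuck and Zimmer \cite{SZ}. Atar and Levit \cite{AL} recently proved a conjecture of Thomas: every non-trivial ergodic invariant random subgroup of $\SL_\infty(\FF_q)$ is the stabilizer of $k$ random vectors and $\ell$ random functionals. In particular, it contains a transvection with probability $q^{-k-\ell}$.

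There is no unconditional theorem of this kind for $\Aut(F_n)$. Already its quotient $\Out(F_n)$ has continuum many non-atomic ergodic invariant random subgroups \cite{BGK}; see also \cite{GH}. Our first result says that rigidity does hold once the Nielsen transformation is seen, even with exponentially small probability.

\begin{theorem}\label{thm:irs}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ and let $\mu$ be an ergodic invariant random subgroup of $\SAut(F_n)$ with
\[
p=\mu(\{H:\lambda\in H\})\ge 2^{-cn}.
\]
Then $\mu$ is the uniform measure on the conjugacy class of a congruence subgroup, and $|p-1/m|\le2^{-3cn}$ for some positive integer $m$. For each $n$ there are only finitely many such $\mu$.
\end{theorem}

Applying this to the stabilizer of a random point gives the following.

\begin{corollary}
Let $n\ge n_0$. An ergodic probability measure preserving action of $\SAut(F_n)$ in which $\lambda$ fixes a set of measure at least $2^{-cn}$ is isomorphic to the action on the cosets of a congruence subgroup.
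\end{corollary}

\begin{example}
Let $K$ be a fixed finite group and $X_K\subseteq K^n$ its set of generating $n$-tuples. The transformation $\lambda$ fixes $a\in X_K$ exactly when $a_1=1$, which happens with probability close to $1/|K|$. Further examples come from the action of $\SL_n(\ZZ)$ on tuples of vectors and functionals modulo a prime, as in \cite{AL}.

The transformation $\lambda$ cannot be replaced by its square. Almost all orbits of $G$ on $\mathrm O(2)^n$ are infinite, yet $\lambda^2$ fixes every tuple whose first entry is a reflection.
\end{example}

\subsection{Thoma characters}
A \emph{trace} on $G$ is a positive-definite class function with value $1$ at the identity. A \emph{character} is an extreme point of the set of traces. Each character is either the normalized character of a finite-dimensional irreducible representation, or comes from a representation that generates a $\mathrm{II}_1$ factor.

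The action of $G$ on $X_K$ lifts to $\hX_K=X_K\times K^{\ab}$ as follows. The move $a_i\mapsto a_ia_j$ leaves the last coordinate unchanged, and the move $a_i\mapsto a_ja_i$ multiplies it by the class of $a_j$. The kernel of this action is a congruence subgroup (see Section~\ref{sub:tuples}). Theorem~\ref{thm:irs} will be deduced from the following result, which has the same constants.

\begin{theorem}\label{thm:char}
Let $n\ge n_0$ and let $\tau$ be a character of $\SAut(F_n)$ with $|\tau(\lambda)|\ge2^{-cn-1}$. Then there is a finite group $K$ such that $\tau$ is the normalized character of an irreducible constituent of $\ell^2(\hX_K)$, and
\[
\bigl|\tau(\lambda)-1/|K|\bigr|\le2^{-3cn-1}.
\]
In particular, if a unitary representation of $\SAut(F_n)$ generates a $\mathrm{II}_1$ factor, then the trace of $\lambda$ has modulus less than $2^{-cn}$.
\end{theorem}

An exponential threshold is of the correct order for this statement. Indeed, a normalized cuspidal character of $\SL_n(\FF_2)$ takes the negative value $-1/(2^{n-1}-1)$ at a transvection. We have not tried to optimize $c$.

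\subsection{Permutation stability}
An \emph{almost-action} of $G$ is a sequence of maps $f_i:G\to\operatorname{Sym}(Z_i)$, with $Z_i$ finite, such that for all $g,h$ the permutations $f_i(g)f_i(h)$ and $f_i(gh)$ agree on a proportion $1-o(1)$ of $Z_i$. In \cite{AL}, the classification of invariant random subgroups is used to correct almost-actions of certain amenable groups. We obtain a partial result of this type for $G$. Let $\Sigma^+$ be the generating set consisting of the automorphisms $x_i\mapsto x_ix_j$ and $x_i\mapsto x_jx_i$.

\begin{corollary}\label{cor:stab}
Fix $n\ge n_0$. Let $(f_i)$ be an almost-action of $\SAut(F_n)$ in which the proportion of fixed points of $f_i(\lambda)$ tends to $p$. Then the permutations $f_i(s)$, $s\in\Sigma^+$, preserve a subset of $Z_i$ of proportion at least $p-2^{-cn}-o(1)$, on which they define a true action with congruence stabilizers.
\end{corollary}

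\subsection{Earlier work and future directions}
The model for Theorem~\ref{thm:char} is Bekka's classification of the characters of $\SL_n(\ZZ)$ \cite{Bek}. It has been extended to higher rank lattices (see \cite{BH}) and to elementary groups over commutative Noetherian rings \cite{LL}. The characters of $\SL_\infty(\FF_q)$ were found by Skudlarek \cite{Sku}. The passage from characters to invariant random subgroups is used in \cite{PT} and \cite{AL}.

For $\Aut(F_n)$, the closest results we know of concern particular or small actions. Cantat, Dupont and Martin-Baillon \cite{CDM} classify the invariant measures on $B^n$, where $B$ is a compact Lie group and $n$ is large. Baumeister, Kielak and Pierro \cite{BKP} determine the smallest non-abelian quotient and rule out non-trivial actions of $G$ on small sets. In the results above, the action or representation is arbitrary, and the finite group $K$ has to be constructed.

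We do not know whether the condition $\tau(\lambda)\neq0$ alone forces a character to be finite-dimensional. It would also be interesting to have analogues for mapping class groups, with $\lambda$ replaced by a Dehn twist.

\subsection{Proof outline}
As in \cite{AL}, we reconstruct the point being acted upon. Consider the action on $X_K$ and a word $w$ in few generators. A tuple $a$ satisfies $a(w)=1$ exactly when it is fixed by the commuting automorphisms $x_t\mapsto x_tw$. For an abstract character, we let $Q(w)$ be the projection onto the vectors fixed by many such automorphisms. The proof has three stages.
\begin{enumerate}
\item Up to exponentially small errors, the projections $Q(w)$ behave like the events $\{w\in N\}$ for a random normal subgroup $N\lhd F_n$. The key fact is that a product of several of the automorphisms $x_t\mapsto x_tw$ is conjugate to a single one.
\item A second moment computation shows that these events describe a true finite quotient $K$ of $F_n$. Property (T) makes this description exactly equivariant.
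\item We compute the holonomy of the graph of Nielsen moves on $X_K$ and obtain an approximate intertwiner from $\ell^2(\hX_K)$. Property (T) makes it exact.
\end{enumerate}
The main external inputs are property (T) for $G$, due to Kaluba, Kielak and Nowak \cite{KKN}, and an orthogonalization theorem of de la Salle \cite{dlS}. The connection between property (T) and Nielsen moves on $X_K$ goes back to Lubotzky and Pak \cite{LP}, and random subproducts go back to Erd\H os and R\'enyi \cite{ER}. The classification of finite simple groups is not used.

\subsection{Organization}
Section~\ref{sec:group} collects the facts we need about $G$. Section~\ref{sec:phases} contains a self-contained probabilistic lemma. Stages (1), (2) and (3) are carried out in Sections~\ref{sec:proj}, \ref{sec:quotient} and~\ref{sec:char}, respectively. Theorem~\ref{thm:irs} and Corollary~\ref{cor:stab} are proved in Section~\ref{sec:irs}.

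\subsection{Standing assumptions and notations}
The rank $n$ is sufficiently large, $F=F_n$, and all implied constants are absolute. Given a trace $\tau$, let $M$ be the von Neumann algebra generated by its GNS representation. We write $\tau$ for the trace on $M$, set $\|x\|_2=\tau(x^*x)^{1/2}$, and identify elements of $G$ with their images in $M$. If $\tau$ is a character then $M$ is a factor.

\section{The special automorphism group of a free group}\label{sec:group}

\subsection{Elementary automorphisms}
A \emph{letter} is an element $x_i^{\pm1}$, and $i$ is its \emph{index}. Let $y$ be a letter and $w$ a word not involving $y^{\pm1}$. Let $e_y(w)\in G$ send $y$ to $yw$ and fix the generators of other indices. Thus $\lambda=e_{x_2}(x_1)$. The \emph{Nielsen generators} of $G$ are the elements $e_y(y')$, where $y'$ is a letter.

The map $w\mapsto e_y(w)$ is a homomorphism. If $y\ne y'$ and neither index occurs in $v$ or $w$, then $e_y(v)$ and $e_{y'}(w)$ commute. If $g$ fixes $y$ and preserves the subgroup generated by the other generators, then $ge_y(w)g^{-1}=e_y(g(w))$.

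A \emph{target set} for $w$ is a set $S$ of letters with distinct indices, none of which occurs in $w$. Put $e_S(w)=\prod_{y\in S}e_y(w)$. For $y\in S$ we have
\begin{equation}\label{eq:merge}
h\,e_y(w)\,h^{-1}=e_S(w),\qquad\text{where } h=\prod_{y'\in S\setminus\{y\}}e_{y'}(y^{-1}).
\end{equation}
Indeed, both sides send $y$ to $yw$, and both fix the elements $y'y^{-1}$ and the remaining generators.

We call two words $v,w$ \emph{independent} if some generator occurs exactly once in $v$ and not in $w$, and another occurs exactly once in $w$ and not in $v$. Replacing these two generators by $v$ and $w$ then gives a basis of $F$. For a set of indices $S=\{i_1<\dots<i_j\}$, the \emph{subproduct} $u_S$ is the word $x_{i_1}\cdots x_{i_j}$. If $S,S'$ are uniform independent subsets of a set of size $m$, then $u_S$ and $u_{S'}$ are independent with probability at least $1-2(3/4)^m$.

\subsection{Generating tuples}\label{sub:tuples}
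We identify a tuple $a\in K^n$ with the homomorphism $x_i\mapsto a_i$, and set $ga=a\circ g^{-1}$. The automorphisms
\[
R_t(w)=e_{x_t}(w^{-1})\qquad\text{and}\qquad L_t(w)=e_{x_t^{-1}}(w)
\]
replace $a_t$ by $a_t\,a(w)$ and by $a(w)\,a_t$, respectively. The next lemma is standard; see \cite{Pak}.

\begin{lemma}\label{lem:tuples}
Let $K$ be a finite group.
\begin{enumerate}
\item A uniform element of $K^m$ fails to generate $K$ with probability at most $|K|(3/4)^m$.
\item If $m\ge3\log_2|K|$, then $\SAut(F_m)$ is transitive on the generating $m$-tuples of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adjoining a random element to a proper subgroup at least halves its index with probability at least $1/2$. So the expectation of the index, counted as zero once it equals one, is multiplied by at most $3/4$ at each step. This gives (1).

For (2), let $a,b$ be generating tuples. Choose sets $I,I'$ of at most $\log_2|K|$ positions on which $a$ and $b$, respectively, generate $K$. Choose $I''$ of size $|I|$ disjoint from both. Use the entries in $I$ to place generators in $I''$. Use these to make all other entries agree with $b$. Finally, use $I'$ to correct $I''$.
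\end{proof}

The action on $\hX_K$ comes from the classical determinant of the Fox Jacobian. Let $B=\FF_2[K^{\ab}]\rtimes K$. The fiber of $B^n\to K^n$ over $a$ is the free module $\FF_2[K^{\ab}]^n$. The automorphisms $R_t(x_j)$ and $L_t(x_j)$ map this fiber linearly onto another fiber, with determinants $1$ and $[a_j]\in K^{\ab}$, respectively. Hence the determinant is a cocycle $\det:G\times X_K\to K^{\ab}$, and $g(a,z)=(ga,\det(g,a)z)$ is the action described in the introduction. Its kernel contains the kernel of the action on $B^n$.

\subsection{Property (T)}
By \cite{KKN}, the Kazhdan constant of $G$ with respect to the Nielsen generators is at least a constant multiple of $n^{-1/2}$. We need only the following consequence.

\begin{theorem}[Kaluba--Kielak--Nowak]\label{thm:T}
In any unitary representation of $G$, each vector $\xi$ lies within distance $n\max_s\|s\xi-\xi\|$ of an invariant vector, where $s$ ranges over the Nielsen generators.
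\end{theorem}

\section{Exchangeable phases}\label{sec:phases}

The relation \eqref{eq:merge} strongly constrains the joint spectrum of the commuting elements $e_y(w)$. In this section we extract its consequences, with exponentially small errors.

\begin{lemma}\label{lem:phases}
Let $z_1,\dots,z_k$ be exchangeable random variables on the unit circle, and write $z_S=\prod_{t\in S}z_t$. Assume that for all $j\ge0$ and all non-empty $S\subseteq\{j+1,\dots,k\}$, the tuples $(z_1,\dots,z_j,z_S)$ and $(z_1,\dots,z_j,z_{j+1})$ have the same law. Let $b_j=\PP(z_1=\dots=z_j=1)$, and let $r$ be the number of indices $t$ with $z_t\ne1$. Then:
\begin{enumerate}
\item $b_j-b_k\le2^{1-j}$ for all $j\le k$;
\item $\EE\bigl[\mathbf 1_{r\ge1}\prod_t|(1+z_t)/2|\bigr]=O(2^{-\alpha_0k})$ for an absolute constant $\alpha_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $j+2\le k$ and let $A$ be the event $z_1=\dots=z_j=1$. Then
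\[
b_j-b_{j+1}=\PP(A,\ z_{j+1}\ne1,\ z_{j+2}=1)+\PP(A,\ z_{j+1}\ne1,\ z_{j+2}\ne1).
\]
The first term equals $b_{j+1}-b_{j+2}$. The second is at least $\PP(A,\ z_{j+1}z_{j+2}=1)-b_{j+2}$, which also equals $b_{j+1}-b_{j+2}$. By induction $b_j-b_{j+1}\le2^{-j}$, and (1) follows.

(2) We may assume $k$ is large. Let $Z$ be the multiset of values of the $z_t$. Given $Z$, the order of these values is uniformly random. If $1\le r\le k/8$, then the first $j=\lfloor k/2\rfloor$ variables all equal $1$ with conditional probability at least $(3/4)^j$. So (1) gives
\[
p_0:=\PP(1\le r\le k/8)=O\bigl((2/3)^{k/2}\bigr).
\]

Let $\theta(z)\in[0,\pi]$ be the arc distance from $z$ to $1$, and call $z$ \emph{far} if $\theta(z)>\pi/6$. For $1\le j\le k/200$, put $\rho_j=\max_{t\le j}\theta(z_t)$ and $A_j=\{0<\rho_j\le\pi/6\}$. We show that $\PP(A_j)$ decays exponentially. On $A_{j+1}$, the variable $z_{j+1}$ is the strict maximizer of $\theta$ with conditional probability at most $1/(j+1)$. Therefore
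\begin{equation}\label{eq:drift}
\tfrac j{j+1}\,\PP(A_{j+1})\le\PP\bigl(A_j,\ \theta(z_{j+1})\le\rho_j\bigr)\le\PP\bigl(A_j,\ \theta(z_S)\le\rho_j\bigr),
\end{equation}
where $S$ is an independent uniform subset of $\{j+1,\dots,k\}$. The second inequality uses the hypothesis when $S$ is non-empty, and is trivial when $S$ is empty.

Let $E_j$ be the event that $\theta(z_t)\ge\rho_j$ for at least five indices $t>j$. We claim that on $A_j\cap E_j$, at least $1/32$ of the sets $S$ satisfy $\theta(z_S)>\rho_j$. Fix five such indices and the part $S_0$ of $S$ outside them. We need one successful completion of $S_0$. If $\theta(z_{S_0})>\rho_j$, add nothing. Otherwise, if one of the five has $\theta(z_t)>2\rho_j$, add it. In the remaining case, three of the five have arguments of the same sign. Their product has $\theta\in[3\rho_j,6\rho_j]$, since $6\rho_j\le\pi$, and we add these three. This proves the claim.

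Next, condition on $Z$ with $r>k/8$. If $Z$ has at least five far points, then $A_j$ implies $E_j$. If it has at most four, then $\PP(A_j\mid Z)\ge\frac18-\frac{4j}k\ge\frac1{10}$. On the other hand, $E_j$ can fail only if one of the five points with largest $\theta$ is among the first $j$, which has probability at most $\frac1{40}$. In both cases $\PP(A_j\cap E_j\mid Z)\ge\frac12\PP(A_j\mid Z)$. Hence $\PP(A_j\cap E_j)\ge\frac12\PP(A_j)-p_0$. For $j\ge128$, inequality \eqref{eq:drift} now gives
\[
\PP(A_{j+1})\le\tfrac{129}{128}\bigl(\tfrac{63}{64}\PP(A_j)+p_0\bigr)\le0.993\,\PP(A_j)+2p_0.
\]
So $\PP(A_j)=O(0.993^j)$ for $j=\lfloor k/200\rfloor$.

Suppose $r>k/8$ and $Z$ has at most $k/1000$ far points. Then $\PP(A_j\mid Z)\ge0.998^j/10$, so such multisets have probability $O((0.993/0.998)^j)$. If there are more than $k/1000$ far points, the product in (2) is at most $\cos(\pi/12)^{k/1000}$. Together with the bound on $p_0$, this proves (2).
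\end{proof}

\section{The projections associated to a trace}\label{sec:proj}

Let $\tau$ be a trace on $G$ and set $k=\lfloor n/10\rfloor$. Let $w$ involve at most $n/5$ generators, and let $T$ be a target set for $w$ with $|T|\le2k+1$. Consider the abelian group
\[
\Lambda_T(w)=\langle e_y(w):y\in T\rangle,
\]
and let $Q_T(w)\in M$ be the projection onto its invariant vectors.

The joint spectral distribution of the unitaries $e_y(w)$, $y\in T$, with respect to $\tau$ satisfies the hypotheses of Lemma~\ref{lem:phases}. It is exchangeable because each permutation of $T$ is induced by an element of $G$ fixing $w$; the determinant is corrected by inverting an unused generator. The second hypothesis follows from \eqref{eq:merge}, since $h$ commutes with $e_y(w)$ for $y\in T\setminus S$. So for $|T|=k$ and $T\subseteq T'$ with $|T'|\le 2k+1$, we have
\begin{equation}\label{eq:stable}
\tau\bigl(Q_T(w)-Q_{T'}(w)\bigr)\le2^{1-k},
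\end{equation}
\begin{equation}\label{eq:average}
\Bigl\|\,2^{-k}\sum_{S\subseteq T}e_S(w)-Q_T(w)\Bigr\|_2^2=O(2^{-\alpha_0k}).
\end{equation}

In this section, $A\approx B$ means that $\|A-B\|_2\le2^{-\alpha n}$ for some absolute constant $\alpha>0$. Given two target sets $T,T'$ of size $k$, there is a third whose indices are disjoint from both. Applying \eqref{eq:stable} four times shows that $Q_T(w)\approx Q_{T'}(w)$.

Define $Q(w)=Q_T(w)$, where $T$ consists of the first $k$ generators not occurring in $w$. Then $Q(1)=1$, $Q(w^{-1})=Q(w)$ and $\lambda Q(x_1)=Q(x_1)$. Put
\[
\eps=\tau(Q(x_1)),\qquad T_0=\{x_{k+1},\dots,x_{2k}\},\qquad \nu=2^{-k}\sum_{S\subseteq\{1,\dots,k\}}Q_{T_0}(u_S).
\]

\begin{proposition}\label{prop:Q}
Let $\tau$ be a character, and let $v,w$ together involve at most $n/6$ generators. Then:
\begin{enumerate}
\item $Q(vwv^{-1})\approx Q(w)$;
\item $Q(v)Q(w)\approx Q(w)Q(v)$ and $Q(v)Q(w)(1-Q(vw))\approx0$;
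\item $sQ(w)s^{-1}\approx Q(s(w))$ for each Nielsen generator $s$;
\item $\tau(\lambda)\approx\eps$ and $\nu\approx\eps$;
\item if $v$ and $w$ are independent, then $\tau(Q(v))\approx\eps$ and $\tau(Q(v)Q(w))\approx\eps^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose target sets $T,T',T''$ for both $v$ and $w$, of size $k$ and with disjoint indices.

(1) The element $e_T(v)$ conjugates $Q_T(w)$ to $Q_T(vwv^{-1})$ and commutes with $Q_{T'}(w)$.

(2) The projections $Q_{T'}(v)$ and $Q_{T''}(w)$ commute. Let $P$ be their product, and let $P'=Q_{T\cup T'}(v)\wedge Q_{T\cup T''}(w)$. Then $P'\le P$ and $P'\le Q_T(vw)$. By \eqref{eq:stable} and the identity $\tau(p\wedge q)+\tau(p\vee q)=\tau(p)+\tau(q)$, we have $\tau(P-P')\le2^{2-k}$.

(3) More generally, let $F'\ni w$ be generated by at most $n/5$ of the generators, and suppose $g\in G$ preserves $F'$ and fixes the other generators. Then $gQ_T(w)g^{-1}=Q_T(g(w))$ for any target set $T$ outside $F'$.

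(4) and (5). By \eqref{eq:merge}, we have $\tau(e_S(x_1))=\tau(\lambda)$ for non-empty $S$. So \eqref{eq:average} gives $\tau(\lambda)\approx\eps$. An independent pair $(v,w)$ is the image of $(x_1,x_2)$ under an element $g$ as in (3). Hence $\tau(Q(v))\approx\eps$ and $\tau(Q(v)Q(w))\approx\eps_2$, where $\eps_2=\tau(Q(x_1)Q(x_2))$.

Let $s$ be a Nielsen generator or the identity. For uniform $S,S'\subseteq\{1,\dots,k\}$, the words $s(u_S)$ and $u_{S'}$ are independent with probability at least $1-2(3/4)^{k-2}$. It follows that $\tau(\nu)\approx\eps$ and $\tau(s\nu s^{-1}\nu)\approx\eps_2$. Therefore $s\nu s^{-1}\approx\nu$. Apply Theorem~\ref{thm:T} to the conjugation action on $L^2(M)$. Its invariant vectors are the scalars, since $M$ is a factor. We obtain $\nu\approx\eps$, and then $\eps_2\approx\tau(\nu^2)\approx\eps^2$.
\end{proof}

We now fix the constants. Choose $0<\alpha<1$ so that $\eta=2^{-\alpha n}$ bounds the errors in Proposition~\ref{prop:Q}, the right-hand sides of \eqref{eq:stable} and \eqref{eq:average}, and $(3/4)^k$. Set
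\[
\ell=\lfloor\alpha n/1000\rfloor,\qquad\delta=2^{-\ell/100},\qquad c=\alpha/400000.
\]
Then $\eta\le2^{-1000\ell}$ and $\delta\le2^{1-4cn}$.

\section{The finite quotient associated to a character}\label{sec:quotient}

In this section and the next, $\tau$ is a character with $|\tau(\lambda)|\ge2^{-cn-1}$. In particular $\eps\ge2^{-cn-2}>2\delta$. Call a tuple $a\in X_K$ \emph{redundant} if any $n-2$ of its entries generate $K$. Our aim is the following.

\begin{proposition}\label{prop:field}
There is a finite group $K$ with $|\eps-1/|K||\le\delta$, and there are unit vectors $\xi_a\in L^2(M)$ for $a\in X_K$, with the following properties.
\begin{enumerate}
\item $\xi_{ga}=g\xi_ag^{-1}$ for all $g\in G$ and $a\in X_K$.
\item Let $a$ be redundant and $y$ a letter. Let $w\in\ker a$ omit the index of $y$ and at least one other index. Then $\|e_y(w)\xi_a-\xi_a\|_2\le2\delta^6$.
\end{enumerate}
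\end{proposition}

Note that such a group has order $|K|\le2^{cn+3}$.

\subsection{Passing to commuting projections}
We use \cite[Theorem 1.2]{dlS}. It says that if finitely many positive elements $a_\omega\in M$ satisfy $\sum a_\omega=1$ and $\sum\tau(a_\omega^2)>1-t$, then there are projections $P_\omega\in M$ with $\sum P_\omega=1$ and $\sum\|a_\omega-P_\omega\|_2^2<9t$. For a projection $Q$, write $Q^1=Q$ and $Q^0=1-Q$.

\begin{lemma}\label{lem:commute}
Let $Q_1,\dots,Q_L\in M$ be projections with $\|Q_iQ_j-Q_jQ_i\|_2\le\eta$. Then there are commuting projections $Q_i'\in M$ with $\|Q_i-Q_i'\|_2=O(L\sqrt\eta)$.
\end{lemma}

\begin{proof}
We may assume that $L^2\eta$ is small. For $\omega\in\{0,1\}^L$, put $p_\omega=Q_1^{\omega_1}\cdots Q_L^{\omega_L}$. Then $p=(p_\omega)$ is a unit vector in $\ell^2(\{0,1\}^L;L^2(M))$. Since $\tau$ is a trace, exchanging two adjacent factors in all these products moves the vector by at most $2\eta$. Moving the $i$-th factor to the front shows that
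\[
\bigl\|\bigl((1-Q_i^{\omega_i})p_\omega\bigr)_\omega\bigr\|\le2L\eta.
\]
The elements $a_\omega=p_\omega^*p_\omega$ sum to $1$, and telescoping gives $\|a-p\|\le2L^2\eta$. By the theorem just quoted, there is a partition of unity into projections $P_\omega$ with $\|P-p\|=O(L\sqrt\eta)$. Take $Q_i'=\sum_{\omega_i=1}P_\omega$. Then $\|Q_i-Q_i'\|_2=\|((1-Q_i^{\omega_i})P_\omega)_\omega\|=O(L\sqrt\eta)$.
\end{proof}

Let $\cU=\{u_S:S\subseteq\{1,\dots,\ell\}\}$. For $1\le i\le n$, let $\cU_i$ consist of those members of $\cU$ that do not involve $x_i$; thus $\cU_n=\cU$. Let $\cX$ consist of $1$ and all letters. Define the following subsets of $F$, where powers denote product sets:
\[
\cS=\cU\cup\cU^{-1}\cup\cX,\qquad\cR=\cU\,\cX\,\cU^{-1},\qquad\cW=\cS^{30}.
\]
The number $L=|\cW|$ satisfies $2^\ell\le L\le2^{31\ell}$. Any two words of $\cW$ together involve at most $\ell+60$ generators. By Proposition~\ref{prop:Q} and Lemma~\ref{lem:commute}, there are commuting projections $Q'(w)$, $w\in\cW$, with
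\[
\|Q(w)-Q'(w)\|_2\le L^{-10}.
\]
We regard these as events in a finite probability space, with probability given by $\tau$. Equivalently, we have a random subset $\bN\subseteq\cW$ such that $Q'(w)$ is the event $\{w\in\bN\}$.

\subsection{The random normal subgroup}

\begin{lemma}\label{lem:decode}
There is an event $\cG$ of probability at least $1-\delta^{16}$ on which the following holds. There is a normal subgroup $N\lhd F$ of finite index such that $|\eps-1/[F:N]|\le\delta$, every $\cU_i$ maps onto $F/N$, and $\bN\cap\cS^8=N\cap\cS^8$.
\end{lemma}

\begin{proof}
Let $\cC$ be the event that $1\in\bN$ and that, for all $v,w\in\cS^{10}$,
\[
w\in\bN\ \Rightarrow\ w^{-1},\,vwv^{-1}\in\bN,\qquad\qquad v,w\in\bN\ \Rightarrow\ vw\in\bN.
\]
By Proposition~\ref{prop:Q} and a union bound, $\cC$ fails with probability $O(L^{-8})$. Write $v\sim w$ if $vw^{-1}\in\bN$. On $\cC$ this is an equivalence relation on $\cS^5$. Moreover, for $v,w\in\cS^4$ and $x\in\cX$, the relation $v\sim w$ implies $vx\sim wx$ and $xv\sim xw$.

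Let $d_i(w)$ be the proportion of words $u'\in\cU_i$ with $w\sim u'$. Suppose $w=u_Sx$ or $w=xu_S$, with $u_S\in\cU$ and $x\in\cX$. At least $\ell-|S|-2$ indices in $\{1,\dots,\ell\}\setminus\{i\}$ do not occur in $w$. So for uniform $u',u''\in\cU_i$, the words $wu'^{-1}$ and $wu''^{-1}$ fail to be independent with probability $O((3/4)^{\ell-|S|})$. Proposition~\ref{prop:Q}(5) gives
\[
\EE\,(d_i(w)-\eps)^2=O\bigl((3/4)^{\ell-|S|}\bigr).
\]
The average of the right-hand side over $S$ is $O((7/8)^\ell)$.

Call $u\in\cU$ \emph{typical} if $d_i(ux)$ and $d_i(xu)$ are within $\delta$ of $\eps$ for all $i$ and all $x\in\cX$. Let $\cG$ be the event that $\cC$ holds, that $1$ is typical, and that at most $\delta|\cU|$ words are not typical. By the inequalities of Chebyshev and Markov, $\cG$ fails with probability $O(n^2\delta^{-3}(7/8)^\ell)$. This is at most $\delta^{16}$, since $(7/8)^\ell\le\delta^{19.2}$.

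Assume that $\cG$ holds. Whether $u$ is typical depends only on its equivalence class. If $u$ is typical and $ux\in\cU$, then the class of $ux$ has density at least $\eps-\delta>\delta$ in $\cU$, so $ux$ is typical. Since $\cU$ is closed under taking prefixes, all its members are typical.

Let $\Omega=\cU/{\sim}$. Every class has density within $\delta$ of $\eps$ and meets every $\cU_i$. In particular $|\eps-1/|\Omega||\le\delta$. Each of the words $ux$ and $xu$ is equivalent to a member of $\cU$. So right and left multiplication by letters define commuting right and left actions of $F$ on $\Omega$. The right action is transitive, because $[1]u=[u]$. Let $N$ be the stabilizer of $[1]$ for this action. Since $[1]x=x[1]$ and the two actions commute, the point $[1]x$ also has stabilizer $N$. Hence $N$ is normal and $F/N\cong\Omega$. By construction, $\bN\cap\cR=N\cap\cR$.

Finally, let $w\in\cS^8$, and spell out each of its eight factors in letters. Every prefix $v$ of this spelling lies in $\cS^8$. We claim that $vu^{-1}\in\bN\cap N$ for some $u\in\cU$. This is clear for $v=1$. To pass from $v$ to $vx$, choose $u'\in\cU$ with $uxu'^{-1}\in N$, and write $vxu'^{-1}=(vu^{-1})(uxu'^{-1})$. Taking $v=w$, we see that the four statements $w\in\bN$, $u\in\bN$, $u\in N$ and $w\in N$ are equivalent.
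\end{proof}

\subsection{Equivariance}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Let $Y$ be the finite $G$-set of normal subgroups $N\lhd F$ with $|\eps-1/[F:N]|\le\delta$. Let $Y_0\subseteq Y$ consist of those $N$ for which $\cU$ maps onto $F/N$. By Schreier's lemma, each $N\in Y_0$ is generated by $N\cap\cR$. So the events
\[
A_N=\{\bN\cap\cR=N\cap\cR\},\qquad N\in Y_0,
\]
are disjoint. Define $\Xi\in\ell^2(Y;L^2(M))$ by letting $\Xi(N)$ be the projection $A_N$ for $N\in Y_0$, and zero otherwise. Then $1-\delta^{16}\le\|\Xi\|^2\le1$. Let $G$ act by $(g\Xi)(N)=g\,\Xi(g^{-1}N)\,g^{-1}$.

Let $s$ be a Nielsen generator that alters $x_i$. Then $s(\cU)\subseteq\cS^3$, and hence $s(\cR)\subseteq\cS^8$. For $w\in\cR$, the projections $sQ'(w)s^{-1}$ and $Q'(s(w))$ are at distance $O(L^{-10})$. For two commuting families of projections $(P_j)$ and $(P'_j)$, telescoping gives
\[
\Bigl(\sum_\omega\Bigl\|\prod_jP_j^{\omega_j}-\prod_j(P'_j)^{\omega_j}\Bigr\|_2^2\Bigr)^{1/2}\le\sqrt2\sum_j\|P_j-P_j'\|_2.
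\]
So $s\Xi$ is within $O(L^{-9})$ of the vector that is supported on $sY_0$ and whose value at $N$ is the event
\[
A_N^s=\{\bN\cap s(\cR)=N\cap s(\cR)\}.
\]
On $\cG$, the subgroup $N$ of Lemma~\ref{lem:decode} lies in $Y_0$. It also lies in $sY_0$, because $s(\cU)\supseteq\cU_i$. Moreover, both $A_N$ and $A^s_N$ hold. Therefore $\langle s\Xi,\Xi\rangle\ge1-\delta^{16}-O(L^{-9})$, and $\|s\Xi-\Xi\|\le2\delta^8$. Theorem~\ref{thm:T} provides an invariant vector $\Xi'$ with $\|\Xi'-\Xi\|\le\delta^7$.

The projections $\Xi(N)$ with $x_1\in N$ are orthogonal and lie below $Q'(x_1)$. Since $\lambda Q(x_1)=Q(x_1)$, we have $\sum_{N\ni x_1}\|(\lambda-1)\Xi(N)\|_2^2\le4L^{-20}$. It follows that
\[
\sum_{N\ni x_1}\|(\lambda-1)\Xi'(N)\|_2^2\le10\,\delta^{14}\sum_N\|\Xi'(N)\|_2^2.
\]
The same inequality must hold on some $G$-orbit in $Y$ on which $\Xi'$ is non-zero. Let $K=F/N$ for some $N$ in this orbit. By Lemma~\ref{lem:tuples}, $G$ is transitive on $X_K$, so the map $a\mapsto\ker a$ sends $X_K$ onto the orbit with fibers of equal size. Let $\xi_a$ be the normalization of $\Xi'(\ker a)$. Then (1) holds.

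Let $X'$ be the set of $a\in X_K$ such that $a_1=1$ and $a_3,\dots,a_n$ generate $K$. By Lemma~\ref{lem:tuples}(1), $|X'|\ge|X_K|/(2|K|)$. The centralizer of $\lambda$ contains $\SAut(\langle x_3,\dots,x_n\rangle)$ and the elements $L_2(x_j)$ for $j\ge3$. So it is transitive on $X'$, by Lemma~\ref{lem:tuples}(2). Hence $\|\lambda\xi_a-\xi_a\|_2$ is constant on $X'$, and
\[
\|\lambda\xi_a-\xi_a\|_2^2\le20|K|\delta^{14}\le\delta^{12}\qquad\text{for all }a\in X'.
\]

Now let $a,y,w$ be as in (2), and let $j$ be the other omitted index. As $a$ is redundant, there is a word $v$ omitting both indices with $a(v)=a_j$. Let $q$ be either $x_jv^{-1}$ or $wx_jv^{-1}$. Then $a(q)=1$, and $x_j$ occurs exactly once in $q$. So there is $g\in G$ that sends $x_1$ to $q$, sends $x_2$ to $y$, and sends $x_3,\dots,x_n$ to the remaining generators up to inversion. We have $g\lambda g^{-1}=e_y(q)$ and $g^{-1}a\in X'$. By (1), $\|e_y(q)\xi_a-\xi_a\|_2\le\delta^6$. Since $e_y(w)=e_y(wx_jv^{-1})\,e_y(x_jv^{-1})^{-1}$, this proves (2).
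\end{proof}

\section{Characters of \texorpdfstring{$\SAut(F_n)$}{SAut(Fn)}}\label{sec:char}

Keep $K$ and $(\xi_a)$ from Proposition~\ref{prop:field}, and put $\sigma=\delta^6$. We construct an almost equivariant map $\hX_K\to L^2(M)$, where $G$ now acts on $L^2(M)$ by left multiplication.

\subsection{Moves}
Regard $g\in G$ as an \emph{arrow} from $a\in X_K$ to $ga$. Define the distance between two arrows $g,g'$ from $a$ to the same tuple to be $\|g\xi_a-g'\xi_a\|_2$. This distance is unchanged by composing with a third arrow on either side. For composition on the right, this follows from the identity $h\xi_b=\xi_{hb}h$.

Let $a$ be redundant, $t$ an index and $\kappa\in K$. Choose a word $w$ with $a(w)=\kappa$ that involves at most $1+\log_2|K|$ generators and does not involve $x_t$. We denote the arrows $R_t(w)$ and $L_t(w)$ starting at $a$ by $R_t(\kappa)$ and $L_t(\kappa)$, and call them right and left \emph{moves}. By Proposition~\ref{prop:field}(2), a different choice of $w$ changes a move by at most $2\sigma$.

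The following relations hold up to $O(\sigma)$, provided all tuples involved are redundant:
\begin{itemize}
\item $R_t(1)=L_t(1)=1$;
\item $R_t(\kappa')R_t(\kappa)=R_t(\kappa\kappa')$ and $L_t(\kappa)L_t(\kappa')=L_t(\kappa\kappa')$;
\item $R_t(\kappa)$ commutes with $L_t(\kappa')$;
\item any two moves with distinct indices $t,t'$ commute.
\end{itemize}
The first three follow from Proposition~\ref{prop:field}(2) and the corresponding identities for words. For the last, redundancy allows us to choose both words to omit $x_t$ and $x_{t'}$, and then the automorphisms commute exactly.

\subsection{Holonomy}
Split $\{1,\dots,n\}$ into ten intervals of length at least $\lfloor n/10\rfloor$. Let $X_j\subseteq X_K$ be the set of tuples whose entries generate $K$ on all but at most $j$ of the intervals. Tuples in $X_7$ are redundant. By Lemma~\ref{lem:tuples}(1), the complement of $X_0$ in $X_K$ has proportion $O(|K|(3/4)^{n/10})$.

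Fix a base tuple $o\in X_0$. For $a\in X_5$, define an arrow from $o$ to $a$ by
\[
\gamma_a=R_n(o_n^{-1}a_n)\cdots R_1(o_1^{-1}a_1).
\]
If $a\in X_j$, then all intermediate tuples lie in $X_{j+1}$. The \emph{holonomy} of an arrow $g$ from $a$ to $a'$, with $a,a'\in X_5$, is the loop $\gamma_{a'}^{-1}g\gamma_a$ at $o$. Holonomy is multiplicative under composition.

\begin{lemma}\label{lem:holonomy}
There are loops $D(\kappa)$ at $o$, for $\kappa\in K$, such that the following hold up to $O(|K|n^2\sigma)$.
\begin{enumerate}
\item A right move between tuples of $X_3$ has trivial holonomy, and a left move $L_t(\kappa)$ between such tuples has holonomy $D(\kappa)$.
\item $D(\kappa)D(\kappa')=D(\kappa\kappa')$, and $D(\kappa)$ depends only on the class of $\kappa$ in $K^{\ab}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R_t(\kappa)$ take $a$ to $a'$, with both in $X_5$. In the product $R_t(\kappa)\gamma_a$, commute $R_t(\kappa)$ past the moves of larger index and merge it with the move of index $t$. The result is $\gamma_{a'}$. All tuples involved lie in $X_6$, so the holonomy is trivial up to $O(n\sigma)$.

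Let $L_t(\kappa)$ take $a\in X_3$ to $a'$. In the product $L_t(\kappa)\gamma_a$, commute $L_t(\kappa)$ past all $n$ right moves. We obtain the move $L_t(\kappa)$ from $o$ to a tuple $o'$, followed by $n$ right moves from $o'$ to $a'$ inside $X_5$. By the previous paragraph, the holonomy equals
\[
D_t(\kappa):=\gamma_{o'}^{-1}L_t(\kappa)
\]
up to $O(n^2\sigma)$. This loop does not depend on $a$. The relations between moves now show that, up to $O(n^2\sigma)$, each $D_t$ is a homomorphism and $D_t(\kappa)$ commutes with $D_{t'}(\kappa')$ for $t\ne t'$.

To compare different indices we use a standard relation in $G$ (compare \cite{Ger}). Write $(p,q)$ for the entries in positions $t$ and $t'$. The two sequences of Nielsen moves
\begin{align*}
(p,q)&\to(pq,q)\to(pq,p^{-1})\to(q,p^{-1}),\\
(p,q)&\to(p,p^{-1}q)\to(q,p^{-1}q)\to(q,p^{-1})
\end{align*}
define the same element of $G$. Each contains exactly one left move, namely $L_t(p^{-1})$ in the first and $L_{t'}(p^{-1})$ in the second. Start them at the tuple obtained from $o$ by putting $\kappa^{-1}$ in position $t$. They stay in $X_2$, so $D_t(\kappa)=D_{t'}(\kappa)$ up to $O(n^2\sigma)$.

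Thus, up to $O(n^2\sigma)$, the map $D=D_1$ is a homomorphism with commuting values. Every element of $[K,K]$ is a product of at most $|K|$ commutators, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
We have $|\tau(\lambda)-1/|K||\le\eta+\delta\le2^{-3cn-1}$. Choose a representative $\kappa_z\in K$ of each $z\in K^{\ab}$. Define $\Theta\in\ell^2(\hX_K;L^2(M))$ by
\[
\Theta(a,z)=\gamma_aD(\kappa_z)\,\xi_o\quad\text{if }a\in X_0,\qquad\Theta(a,z)=0\quad\text{otherwise}.
\]
Let $G$ act by $(g\Theta)(\hat a)=g\,\Theta(g^{-1}\hat a)$. If $s$ is a Nielsen generator and $a,sa\in X_0$, then Lemma~\ref{lem:holonomy} and the definition of the action on $\hX_K$ give
\[
\|s\,\Theta(a,z)-\Theta(s(a,z))\|_2=O(|K|n^2\sigma).
\]
This bound is exponentially small, and so is the proportion of tuples outside $X_0$. Hence $\|s\Theta-\Theta\|<\|\Theta\|/n$. By Theorem~\ref{thm:T}, there is a non-zero invariant vector, that is, a non-zero intertwiner $\ell^2(\hX_K)\to L^2(M)$.

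So the GNS representation of $\tau$ contains an irreducible constituent of $\ell^2(\hX_K)$. As it is a factor representation, it is a multiple of this constituent, and $\tau$ is the normalized character of the constituent.
\end{proof}

\section{Invariant random subgroups of \texorpdfstring{$\SAut(F_n)$}{SAut(Fn)}}\label{sec:irs}

Theorem~\ref{thm:char} quickly shows that the subgroups in Theorem~\ref{thm:irs} have finite index. To see that they are congruence subgroups, we must control most constituents of the permutation representation, rather than only one. We do this first.

\subsection{Finite transitive actions}

\begin{proposition}\label{prop:pure}
Let $Z$ be a finite transitive $G$-set, and let $p$ be the proportion of points fixed by $\lambda$. Write the normalized character of $\ell^2(Z)$ as a convex combination $\sum\theta_\tau\tau$ of characters. Then
\[
\sum\theta_\tau\,|\tau(\lambda)-p|^2=O(\eta^{1/3}).
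\]
\end{proposition}

\begin{proof}
We work with operators on $\ell^2(Z)$ and the normalized trace. Let $A^\circ$ denote the off-diagonal part of a matrix $A$. Let $\nu_0$ act on the isotypic component of each $\tau$ as the scalar $\tau(\lambda)$. It commutes with $G$, so all its diagonal entries equal its normalized trace $p$. The sum to be estimated is therefore $\|\nu_0^\circ\|_2^2$. By Proposition~\ref{prop:Q}(4), applied to each $\tau$, we have $\|\nu-\nu_0\|_2\le2\eta$. So it suffices to bound $\|\nu^\circ\|_2^2$.

Write $T=T_0$. For $z\in Z$ and $i=1,2$, let $O_i(z)$ be the orbit of $z$ under $\Lambda_T(x_i)$. The projection $Q_T(x_i)$ averages over these orbits. Hence
\[
I:=\bigl\langle Q_T(x_1)^\circ,Q_T(x_2)^\circ\bigr\rangle=\frac1{|Z|}\sum_{z\in Z}\frac{|O_1(z)\cap O_2(z)|-1}{|O_1(z)|\,|O_2(z)|}.
\]
Each independent pair of subproducts of $x_1,\dots,x_k$ is the image of $(x_1,x_2)$ under an element of $\SAut(F_k)$. Conjugation by that element preserves off-diagonal parts. So $\|\nu^\circ\|_2^2\le I+2\eta$.

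Put $m=\eta^{-1/3}$. The points $z$ for which one of the two orbits has more than $m$ elements contribute at most $1/m$ to $I$. Let $T'=\{x_{2k+1},\dots,x_{3k}\}$. Call one of the remaining points $z$ \emph{regular} if:
\begin{enumerate}
\item[(a)] for $\{i,j\}=\{1,2\}$, the orbits of $z$ under $\Lambda_{T'}(x_i)$ and under $\Lambda_{T\cup T'\cup\{x_j\}}(x_i)$ both equal $O_i(z)$;
\item[(b)] every point of $O_2(z)$ has the form $e_S(x_2)z$ with $S\subseteq T$.
\end{enumerate}
The trace of the projection onto the invariant vectors of a group is the mean reciprocal size of the orbit of a point. For abelian groups, the size of an orbit of a subgroup divides that of the orbit containing it. So by \eqref{eq:stable}, the points violating (a) form a proportion $O(m\eta)$ of $Z$. A point violating (b) gives a matrix entry of modulus at least $1/m$ in the operator in \eqref{eq:average}. These points therefore form a proportion at most $m^2\eta$.

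It remains to show that $O_1(z)\cap O_2(z)=\{z\}$ for regular $z$. Let $z'$ lie in this intersection, and write $z'=e_S(x_2)z$ using (b). By (a), there are elements
\[
b_1\in\Lambda_{T'}(x_1)\,e_{x_2}(x_1),\qquad b_2\in\Lambda_{T'}(x_2)\,e_{x_1}(x_2)
\]
that fix $z$. Since $b_1$ commutes with $\Lambda_T(x_1)$, it also fixes $z'$. We have
\[
b_1e_S(x_2)b_1^{-1}=e_S(x_2)e_S(x_1),\qquad b_2e_S(x_1)b_2^{-1}=e_S(x_1)e_S(x_2).
\]
Applying the first identity to $z$ gives $z'=e_S(x_2)e_S(x_1)z$, so $e_S(x_1)z=z$. Applying the second to $z$ then gives $z=e_S(x_1)z'$. Hence $z'=z$, and $I=O(\eta^{1/3})$.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{thm:irs}]
The function $\chi(g)=\mu(\{H:g\in H\})$ is a trace. It is a matrix coefficient of the representation $\int^\oplus\ell^2(G/H)\,d\mu(H)$. Write $\chi$ as an integral of characters \cite{Tho}. Since $\chi(\lambda)\ge2^{-cn}$, the set of characters with $|\tau(\lambda)|\ge2^{-cn-1}$ has positive measure. By Theorem~\ref{thm:char} this set is finite. So one of its members has positive mass $\theta$, and that character equals $1$ on a subgroup $\Gamma$ of finite index.

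The function $\chi-\theta$ is then positive definite on $\Gamma$, so the direct integral has a non-zero $\Gamma$-invariant vector. Thus, with positive probability, $\Gamma$ has a finite orbit on $G/H$, and $H$ has finite index. There are only countably many subgroups of finite index. By ergodicity, $\mu$ is uniform on the conjugacy class of one such subgroup $H$.

Apply Proposition~\ref{prop:pure} to $Z=G/H$. The characters with $|\tau(\lambda)-p|\le\eta^{1/8}$ have total weight greater than $1/2$. By Theorem~\ref{thm:char}, each of them occurs in $\ell^2(\hX_K)$ for a finite group $K$ with $|p-1/|K||\le2^{-3cn}$. Since $p\ge2^{-cn}$, this inequality determines the order $m=|K|$, and $m\le2^{cn+1}$.

Let $\Gamma_m$ be the intersection of the kernels of the actions on $\hX_K$, over all groups $K$ of order $m$. It is a normal congruence subgroup. Its invariant vectors make up more than half of the dimension of $\ell^2(G/H)$. But this proportion equals $1/[H\Gamma_m:H]$, so $\Gamma_m\le H$. Hence $H$ is a congruence subgroup, and there are only finitely many possibilities for it.
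\end{proof}

\subsection{Almost-actions}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
The permutations $f_i(s)$ define an action on $Z_i$ of the free group $\Phi$ on $\Sigma^+$. Let $\mu_i$ be the law of the stabilizer of a uniform point. Any weak-$*$ limit point $\mu$ of $(\mu_i)$ is supported on subgroups containing the kernel of $\Phi\to G$. So $\mu$ is an invariant random subgroup of $G$ that contains $\lambda$ with probability $p$.

The ergodic components of $\mu$ to which Theorem~\ref{thm:irs} applies have total mass at least $p-2^{-cn}$. They are supported on a fixed finite, conjugation-invariant set of congruence subgroups. The preimages of these subgroups have finite index in $\Phi$, so they are isolated points of its space of subgroups. Therefore $\mu_i$ gives them mass at least $p-2^{-cn}-o(1)$. The points of $Z_i$ with these stabilizers form the required subset.
\end{proof}

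\end{document}
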